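\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[The vanishing of Hochster's $\theta$ invariant]
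{An elementary proof of the vanishing of Hochster's $\theta$ invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dao conjectured that Hochster's $\theta$ invariant is zero for every
even-dimensional isolated hypersurface singularity containing a field. Walker
proved this in positive characteristic, under finite type and smoothness
hypotheses, using higher algebraic $K$-theory and \'etale cohomology.

We give a short proof that uses only matrices and differential forms. It is the
same in all characteristics and needs none of the extra hypotheses. We lift the
entries of two matrix factorizations to characteristic zero and write $\theta$
as a finite sum of explicit integrals, each of which vanishes for degree reasons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be a \emph{hypersurface}, that is, the quotient of a regular Noetherian
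ring by a non-zero-divisor, and let $M$ and $N$ be finitely generated
$R$-modules. For large $i$ the modules $\Tor_i^R(M,N)$ repeat with period two.
When they also have finite length, as they do if the singularities of $R$ are
isolated, Hochster \cite{Hochster} attaches to the pair the integer
$$
\theta^R(M,N)=\length\Tor^R_{2i}(M,N)-\length\Tor^R_{2i+1}(M,N),\qquad i\gg0.
$$

Dao \cite[3.15]{Dao} conjectured that $\theta^R=0$ if $R$ is an isolated
singularity of even dimension containing a field. Moore, Piepmeyer, Spiroff and
Walker \cite{MPSW} settled the graded case. In characteristic zero there is a
topological proof by Buchweitz and van Straten \cite{BvS}, and an algebraic one
by Polishchuk and Vaintrob \cite{PV}. The latter rests on a Riemann--Roch
formula with values in the ground field, and in characteristic $p$ such a
formula can determine $\theta$ only modulo $p$. Walker \cite{Walker} reached
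characteristic $p$ by carrying the topological argument over to \'etale
$K$-theory.

Our goal is an elementary proof of the following statement. A slightly more
general local version is Theorem \ref{thm:local}.

\begin{thm}\label{thm:intro}
Let $R$ be a hypersurface of finite Krull dimension that contains a field.
Assume that the non-regular locus of $R$ consists of finitely many maximal
ideals, each of even height. Then $\theta^R(M,N)=0$ for all finitely generated
$R$-modules $M$ and $N$.
\end{thm}

This contains all the vanishing theorems for $\theta$ in \cite{Walker}
(1.2 and 7.15--7.17 in the arXiv numbering):

\begin{ex}\label{ex:walker}
Let $V$ be a discrete valuation ring with uniformizer $t$, and let $T$ be a
regular, flat $V$-algebra of finite type. Suppose that $R=T/t$ has pure even
dimension and is smooth over $V/t$ outside finitely many closed points. Then
Theorem \ref{thm:intro} applies to $R$ and to its localizations. Here $V$ may
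have mixed characteristic, since $R$ contains the field $V/t$, and this field
need not be perfect. For $V=k[t]_{(t)}$ we obtain the fiber over $0$ of a
function with isolated critical points on a smooth affine $k$-variety of odd
dimension.
\end{ex}

Beyond basic homological algebra, the proof uses the Cohen structure theory, the
Auslander--Buchsbaum formula and Eisenbud's periodic resolutions. One step may
be useful elsewhere: Theorem \ref{thm:index} computes the Euler characteristic
of a $\Z/2$-graded complex over $k[[x_1,\dots,x_r]]$ as an integer, and not just
modulo the characteristic of $k$.

\section{Overview}

This section compares our argument with earlier ones. The proofs do not depend
on it.

\subsection{The argument}
After completing, $R=k[[x_1,\dots,x_r]]/f$ with $r$ odd, and $\theta^R(M,N)$ is
the Euler characteristic of $X\otimes Y$ for matrix factorizations $X$ of $f$
and $Y$ of $-f$. We compute this number by integrating a Chern form of degree
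$2r$ in the variables $x_1,\dots,x_r,y_1,\dots,y_r$. The $y_i$ enter only
through a choice of null-homotopies for powers of the $x_i$.

The Chern form of $X\otimes Y$ is a sum of products $\ch_i(X)\ch_j(Y)$ with
$i+j=r$, and the integral of each product is unchanged when the null-homotopies
are moved from $Y$ to $X$. If they are all on $Y$, then $\ch_i(X)$ is a
$2i$-form in $r$ variables, and so it is zero for $2i>r$. If they are all on
$X$, then $\ch_j(Y)=0$ for $2j>r$. Since $r$ is odd, this disposes of every
product.

In characteristic $p$ we lift the entries of the matrices to characteristic
zero. The lifts satisfy their equations only modulo $p$, but the error can be
included in the curvature. The integral then becomes an infinite series, which
converges $p$-adically. The table shows what replaces each step of
\cite{Walker}.

\begin{center}
{\small
\begin{tabular}{|p{2.25in}|p{2.25in}|}
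\hline
In \cite{Walker} & Here\\
\hline\hline
coefficients $\Z/\ell$ for infinitely many $\ell$ &
a lift of matrix entries\\
\hline
classes in Bott-inverted $K$-theory & supertraces of matrices of forms\\
\hline
Sherman's star pairing and boundary maps & Theorem \ref{thm:index}\\
\hline
specialization and the algebraic Milnor fiber & integration by parts\\
\hline
the theorems of Thomason, Rosenschon--{\O}stv{\ae}r and Illusie &
a form of degree $>r$ in $r$ variables is zero\\
\hline
\end{tabular}}
\end{center}

\subsection{Sources of the ingredients}
The Chern form is Quillen's \cite{Quillen}. Its version for matrix
factorizations is developed by Yu \cite{Yu} and by Brown and Walker \cite{BW}.
Our integral imitates the Gaussian integrals of Mathai and Quillen \cite{MQ}.
Residue formulas built from null-homotopies occur in the work of Dyckerhoff and
Murfet \cite{DM}, and Shoemaker \cite{Shoemaker} has recently proved a
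topological Riemann--Roch formula for matrix factorizations over $\C$.

That Chern characters should not depend on the choice of a lift is the principle
behind crystalline cohomology; see \cite{PetVol} for dg categories. Celikbas and
Walker \cite{CW} lift matrices to the Witt vectors to study $\theta$ in
favorable cases. The last step in the proof of Theorem \ref{thm:index} is a
variant of a construction of Brown and Erman \cite[3.2]{BE}. The description of
$\theta$ by a tensor product is well known. It is combined with a decomposition
by weights, for a different vanishing theorem, in \cite{BMTW}.

\section{Chern forms and their integrals}\label{sec:chern}

Fix a field $k$ of characteristic $p\ge0$ and integers $r,e\ge1$. If $p>0$, let
$\Lambda$ be a complete discrete valuation ring of characteristic zero with
maximal ideal $(p)$ and residue field $k$; one exists for every $k$
\cite[29.1]{Matsumura}. If $p=0$, let $\Lambda=k$. Let $K$ be the fraction field
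of $\Lambda$, with its $p$-adic topology (discrete if $p=0$). Put
$$
S=\Lambda[s][[x_1,\dots,x_r,y_1,\dots,y_r]],\qquad
\fa=(p)+(y_1,\dots,y_r)^2\subset S,\qquad
w=\sum_{i=1}^r x_i^ey_i .
$$
Let $\Omega$ be the exterior algebra over $S$ on the symbols $dx_i,dy_i,ds$, with
the de Rham differential $d$, and set $\vol=dy_1\,dx_1\cdots dy_r\,dx_r$. To
\emph{restrict} a form to $s=0$ or $s=1$ is to substitute that value for $s$ and
$0$ for $ds$.

\subsection{The integral}

\begin{defn}
A series $\omega=\sum_{m\ge0}\omega_m\tau^m/m!$ in $(\Omega\otimes\Q)[[\tau]]$,
with all $\omega_m\in\Omega$, is \emph{admissible} if there is a constant $c$
such that $\omega_m\in\fa^{m-c}\Omega$ for all $m\ge c$.
\end{defn}

The admissible series form a ring that contains $\Omega$ and $\tau$. It is stable
under partial derivatives in $x_i,y_i,s$, and under taking the coefficient of a
product of the symbols $dx_i,dy_i,ds$.

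Let $b=\sum b_{\alpha,\beta,m}\,x^\alpha y^\beta\tau^m$ be an admissible series
of $0$-forms, where $b_{\alpha,\beta,m}\in K[s]$. For $\beta\in\N^r$ put
$|\beta|=\sum\beta_i$ and $\beta!=\prod\beta_i!$, and define
$\alpha(\beta)\in\N^r$ by $\alpha(\beta)_i=e(\beta_i+1)-1$. We set
\begin{equation}\label{eq:int}
\int b=\sum_{\beta\in\N^r}(-1)^{|\beta|}\,\beta!\;
b_{\alpha(\beta),\,\beta,\,|\beta|+2r}.
\end{equation}
The model is integration against $\exp(\tau w)$ in the $y_i$, followed by a
residue in the $x_i$. Write $K\langle s\rangle$ for the ring of power series
whose coefficients tend to $0$, with the topology of uniform convergence of
coefficients. It is complete, and $\partial_s$ and evaluation at $s=0,1$ are
continuous on it.

\begin{lem}\label{lem:parts}
The sum \eqref{eq:int} converges in $K\langle s\rangle$. Moreover, if $z$ is one
of the $x_i$ or $y_i$, then
$$
\int\bigl(\partial_zb+\tau(\partial_zw)\,b\bigr)=0 .
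$$
\end{lem}

\begin{proof}
The term indexed by $\beta$ is $\pm\beta!/(|\beta|+2r)!$ times the coefficient
of $x^{\alpha(\beta)}y^\beta$ in an element of $\fa^{|\beta|-c}$, where $c$ is
fixed and $|\beta|\ge c$. If $p=0$, this coefficient is zero once $|\beta|>2c$.
If $p>0$, its $p$-adic valuation is at least $|\beta|/2-c$. Legendre's formula
says that $v_p(m!)=(m-\sigma(m))/(p-1)$, where $\sigma(m)$ is the sum of the
digits of $m$ in base $p$. It gives
$$
v_p\bigl((|\beta|+2r)!\bigr)-v_p(\beta!)
\le\frac{2r+\sum_i\sigma(\beta_i)}{p-1}=O(\log|\beta|).
$$
So the terms tend to zero, and the sum converges.

Let $u_i\in\N^r$ be the $i$-th unit vector, so that
$\alpha(\beta+u_i)=\alpha(\beta)+eu_i$. The $\beta$-th terms of
$\int\partial_{y_i}b$ and $\int\partial_{x_i}b$ are, respectively,
$$
(-1)^{|\beta|}(\beta+u_i)!\;b_{\alpha(\beta),\,\beta+u_i,\,|\beta|+2r}
\quad\text{and}\quad
(-1)^{|\beta|}e\,(\beta+u_i)!\;b_{\alpha(\beta)+u_i,\,\beta,\,|\beta|+2r}.
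$$
These are the negatives of the $(\beta+u_i)$-th terms of $\int\tau x_i^eb$ and
$\int\tau ex_i^{e-1}y_ib$. In the last two sums the terms with $\beta_i=0$
vanish, so everything cancels.
\end{proof}

For an admissible series $\omega$ of $2r$-forms, we define $\int\omega$ to be the
integral of the coefficient of $\vol$ in $\omega$.

\begin{prop}\label{prop:const}
If $\omega$ is an admissible series of $2r$-forms and $(d+\tau\,dw)\omega=0$,
then $\int\omega|_{s=0}=\int\omega|_{s=1}$.
\end{prop}

\begin{proof}
Write $\omega=b\,\vol+ds\,\eta$, where $\eta$ does not involve $ds$. The
hypothesis expresses $\partial_sb$ as a sum of series
$\partial_zb'+\tau(\partial_zw)b'$, where $z$ runs over the $x_i$ and $y_i$ and
$b'$ is, up to sign, a coefficient of $\eta$. Lemma \ref{lem:parts} gives
$\partial_s\int b=0$. As $K$ has characteristic zero, $\int b$ is constant.
\end{proof}

\subsection{Chern forms}
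Let $W$ be a finite free $\Z/2$-graded $\Lambda$-module. We multiply in
$\Omega\otimes\End(W)$ with the Koszul sign rule, and extend $d$ and the
supertrace by $d(\omega\otimes a)=d\omega\otimes a$ and
$\str(\omega\otimes a)=\omega\str(a)$. Then $d$ is an odd derivation that
commutes with $\str$, and $\str$ kills supercommutators.

\begin{defn}
An \emph{approximate factorization} of $g\in S$ is an odd element
$\Delta\in S\otimes\End(W)$ such that $\Delta^2\equiv g$ modulo $\fa$. Its
\emph{Chern form} is
$$
\ch(\Delta,g)=\str\exp(\tau F),\qquad\text{where }F=\Delta^2-g+d\Delta .
$$
\end{defn}

Since $F$ is even, $\ch(\Delta,g)$ involves only forms of even degree. We write
$\ch_j(\Delta,g)$ for its part of degree $2j$. Chern forms commute with
restriction to $s=0$ and $s=1$, and they are additive on direct sums.

\begin{lem}\label{lem:chern}
Let $\Delta$ and $\Delta'$ be approximate factorizations of $g$ and $g'$.
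\begin{enumerate}
\item Each $\ch_j(\Delta,g)$ is admissible and is killed by $d+\tau\,dg$.
\item $\Delta\otimes1+1\otimes\Delta'$ is an approximate factorization of $g+g'$,
and its Chern form is $\ch(\Delta,g)\ch(\Delta',g')$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expand $F^m$ as a sum of words in $\Delta^2-g$ and $d\Delta$. A non-zero word
contains $d\Delta$ at most $2r+1$ times, and $\Delta^2-g$ has entries in $\fa$.
This gives admissibility. Since
$d(\Delta^2)=d\Delta\,\Delta-\Delta\,d\Delta$, the derivation
$\nabla=d+[\Delta,-]$ satisfies $\nabla F=-dg$. Hence
$$
d\str F^m=\str\nabla(F^m)=-m\,dg\,\str F^{m-1},
$$
which says that $d+\tau\,dg$ kills $\ch(\Delta,g)$. This operator raises the
degree of forms by one, so it kills each $\ch_j(\Delta,g)$.

(2) The two summands anticommute, so the square of their sum is
$\Delta^2\otimes1+1\otimes\Delta'^2$. The associated element $F$ is therefore the
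sum of the commuting elements $F_\Delta\otimes1$ and $1\otimes F_{\Delta'}$, and
$\str$ is multiplicative on tensor products.
\end{proof}

\begin{ex}\label{ex:rankone}
Let $W$ have rank one in each parity, with the even basis vector first, and let
$\Delta=\left[\begin{smallmatrix}0&a\\b&0\end{smallmatrix}\right]$ and $g=ab$.
Then $F=d\Delta$, $\str F^2=2\,db\,da$ and $F^3=0$. Thus
$\ch(\Delta,ab)=\tau^2\,db\,da$.
\end{ex}

\section{Reinterpreting the Euler characteristic}\label{sec:index}

Let $Q=k[[x_1,\dots,x_r]]$, with maximal ideal $\fm$. A \emph{matrix
factorization} of an element $g$ of a commutative ring is a finite free
$\Z/2$-graded module, with a chosen homogeneous basis and an odd operator $\delta$
such that $\delta^2=g$. In this section a \emph{complex} is a matrix
factorization of $0$. A scalar is \emph{null-homotopic} if it acts as
$\delta\lambda+\lambda\delta$ for some odd $\lambda$. For a complex $E$ over $Q$
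with homology of finite length, put $\chi(E)=\length H_0(E)-\length H_1(E)$.

\begin{lem}\label{lem:null}
An exact complex over $Q$ is contractible. If a power of $\fm$ kills the homology
of a complex over $Q$ or $Q[s]$, then $x_1^e,\dots,x_r^e$ are null-homotopic on it
for $e\gg0$.
\end{lem}

\begin{proof}
The cycles of an exact complex are syzygies of arbitrarily high order. Over a
ring of finite global dimension they are therefore projective, and the complex
is contractible. For the second claim, apply this after inverting $x_i$, and
clear denominators.
\end{proof}

Let $(E,D)$ be a complex over $Q$, or over $k[s][[x]]=S/(p,y)$. A \emph{lift} of
$E$ is an approximate factorization $\Delta$ of $w$ that reduces to $D$ modulo
$(p,y)$. For a complex over $Q$ we require that $\Delta$ not involve $s$. If
$x_i^e=D\lambda_i+\lambda_iD$ for all $i$, then
$\Delta=\tilde D+\sum y_i\tilde\lambda_i$ is a lift. Here and below, a tilde
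denotes an arbitrary lifting of the entries of an odd matrix to $\Lambda[[x]]$
(or to $\Lambda[s][[x]]$) that keeps the matrix odd. For a complex $E$ over $Q$
with a lift $\Delta$, define
$$
J(E)=J_e(E)=\int\ch_r(\Delta,w)\in K .
$$

\begin{lem}\label{lem:family}
The number $J(E)$ does not depend on the lift. If $\mathcal E$ is a complex over
$k[s][[x]]$ on which all the $x_i^e$ are null-homotopic, then
$J(\mathcal E|_{s=0})=J(\mathcal E|_{s=1})$.
\end{lem}

\begin{proof}
Two lifts $\Delta,\Delta'$ agree modulo $(p,y)$, so $(\Delta-\Delta')^2$ has
entries in $\fa$. The identity
$$
\bigl((1-s)\Delta+s\Delta'\bigr)^2
=(1-s)\Delta^2+s\Delta'^2-s(1-s)(\Delta-\Delta')^2
$$
shows that $(1-s)\Delta+s\Delta'$ is an approximate factorization of $w$. Apply
Lemma \ref{lem:chern}(1) and Proposition \ref{prop:const} to it. For the second
claim, apply them to a lift of $\mathcal E$.
\end{proof}

\begin{thm}\label{thm:index}
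If $E$ is a complex over $Q$ with homology of finite length, then
$J_e(E)=\chi(E)$ for all $e\gg0$.
\end{thm}

\begin{proof}
All equalities below are asserted for $e\gg0$; each step involves only finitely
many complexes. By Lemma \ref{lem:null}, we may apply Lemma \ref{lem:family} to
any complex over $Q[s]\subset k[s][[x]]$ whose homology is killed by a power of
$\fm$.

\emph{Step 1: additivity.} Suppose the differential of $E$ is block triangular,
and the diagonal blocks $E'$ and $E''$ have homology of finite length. Multiply
the off-diagonal block by $s$. A power of $\fm$ kills the homology of the
resulting complex over $Q[s]$, by the long exact sequence. Hence
$J(E)=J(E'\oplus E'')=J(E')+J(E'')$. Also $J(E[1])=-J(E)$, because reversing
the parity negates $\str$, while negating $\Delta$ does not change $\ch_r$.

\emph{Step 2: quasi-isomorphisms.} Let $E$ be exact, with contracting homotopy
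$h$. Substituting $sx$ for $x$ in $D$ and $h$ gives a contractible complex over
$k[s][[x]]$. So, to compute $J(E)$, we may assume that $D$ and $h$ have entries
in $k$. Lift these entries to $\Lambda$. Then $\Delta=\tilde D+w\tilde h$ is a
lift of $E$, and $d\Delta$ is a multiple of $dw$. Therefore $\ch_r(\Delta,w)=0$
and $J(E)=0$. Applying this and Step 1 to a mapping cone, we see that $J$ is
invariant under quasi-isomorphisms, and in particular under changes of basis.

\emph{Step 3: resolutions.} Let $E$ be a finite free resolution of a module $L$
of finite length, graded modulo $2$. By Step 2, $J(E)$ depends only on $L$. By
Step 1 and the horseshoe lemma, it is additive on short exact sequences of
modules. For $L=k$ take the Koszul complex on $x_1,\dots,x_r$. One lift of it is
the tensor product of the matrices of Example \ref{ex:rankone} with $a=x_i$ and
$b=x_i^{e-1}y_i$. By Lemma \ref{lem:chern}(2) its Chern form is
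$\tau^{2r}(x_1\cdots x_r)^{e-1}\vol$, whose integral is $1$. Thus
$J(E)=\length L$.

\emph{Step 4: the general case.} Put $Z=\ker D$ and $C=E/Z$. Then $D$ induces an
odd injection $\bar D:C\to Z$ with cokernel $H(E)$. Choose finite free
resolutions $(P,\partial)$ of $Z$ and $(P',\partial')$ of $C$, as $\Z/2$-graded
modules, and grade them by total parity. The horseshoe lemma gives a resolution
$\pi:P\oplus P'\to E$ of the module $E$, compatible with these two, with
differential
$\left[\begin{smallmatrix}\partial&\epsilon\\0&\partial'\end{smallmatrix}\right]$.
Lift $\bar D$ to a map of resolutions, and multiply it by $(-1)^j$ in homological
degree $j$. This gives an odd map $\iota:P'\to P$ with
$\partial\iota+\iota\partial'=0$. Hence
$$
D_s=\begin{bmatrix}\partial&\iota+s\epsilon\\0&\partial'\end{bmatrix}
$$
makes $(P\oplus P')[s]$ into a complex $\mathcal E$ over $Q[s]$.

Consider the long exact sequence of the subcomplex $P[s]$. Since $\epsilon$
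vanishes in homological degree $0$, the connecting map $C[s]\to Z[s]$ is
$\bar D$. So $H(\mathcal E)\cong H(E)[s]$, and
$J(\mathcal E|_{s=0})=J(\mathcal E|_{s=1})$.

We have $\pi D_1=D\pi$, and $\pi$ induces the quasi-isomorphisms $P\to Z$ and
$P'\to C$. Thus $\pi:\mathcal E|_{s=1}\to E$ is a quasi-isomorphism. On the other
hand, $\mathcal E|_{s=0}$ is the cone of $\iota$, which is the direct sum of a
resolution of $H_0(E)$ and the shift of a resolution of $H_1(E)$. Steps 1--3 now
give $J(E)=\chi(E)$.
\end{proof}

\section{Vanishing of $\theta$}

We keep the notation $Q=k[[x_1,\dots,x_r]]$.

\subsection{Matrix factorizations}

\begin{thm}\label{thm:mf}
Let $r$ be odd and let $f\in Q$. Let $X$ and $Y$ be matrix factorizations of $f$
and $-f$, and assume that a power of every $x_i$ is null-homotopic on $X$ and on
$Y$. Then $\chi(X\otimes_QY)=0$.
\end{thm}

\begin{proof}
For $e\gg0$ we can choose null-homotopies $\lambda_i$ on $X$ and $\mu_i$ on $Y$
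for each $x_i^e$. Then $\lambda_i\otimes1$ is a null-homotopy for $x_i^e$ on
$X\otimes Y$, so this complex has homology of finite length. Take $e$ so large
that Theorem \ref{thm:index} also holds for $X\otimes Y$. Lift $f$ to
$\tilde f\in\Lambda[[x]]$ and put
\begin{align*}
\Delta_X&=\tilde\delta_X+s\sum y_i\tilde\lambda_i, & g_X&=\tilde f+sw,\\
\Delta_Y&=\tilde\delta_Y+(1-s)\sum y_i\tilde\mu_i, & g_Y&=-\tilde f+(1-s)w.
\end{align*}
Then $\Delta_X$ and $\Delta_Y$ are approximate factorizations of $g_X$ and $g_Y$,
and $g_X+g_Y=w$. So the restriction of $\Delta_X\otimes1+1\otimes\Delta_Y$ to
$s=0$ is a lift of $X\otimes Y$. Theorem \ref{thm:index} and Lemma
\ref{lem:chern}(2) give
$$
\chi(X\otimes Y)=\sum_{i+j=r}\int\omega_{ij}|_{s=0},\qquad\text{where }
\omega_{ij}=\ch_i(\Delta_X,g_X)\ch_j(\Delta_Y,g_Y).
$$
By Lemma \ref{lem:chern}(1) and the Leibniz rule, each $\omega_{ij}$ is admissible
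and is killed by $d+\tau\,dw$. Proposition \ref{prop:const} therefore gives
$\int\omega_{ij}|_{s=0}=\int\omega_{ij}|_{s=1}$.

At $s=0$, the pair $(\Delta_X,g_X)$ involves only the $r$ variables
$x_1,\dots,x_r$. Hence $\omega_{ij}|_{s=0}=0$ if $2i>r$. In the same way,
$\omega_{ij}|_{s=1}=0$ if $2j>r$. Since $i+j=r$ is odd, one of these inequalities
holds. So every term of the sum is zero in $K$, and $K$ has characteristic zero.
\end{proof}

\subsection{Modules}

\begin{thm}\label{thm:local}
Let $R$ be a local hypersurface of even dimension that contains a field. Let $M$
and $N$ be finitely generated $R$-modules such that $M_\fp$ and $N_\fp$ have
finite projective dimension for every non-maximal prime $\fp$. Then
$\theta^R(M,N)=0$.
\end{thm}

\begin{proof}
Replacing a module by a syzygy changes only the sign of $\theta$. So we may assume
that $M$ and $N$ are maximal Cohen--Macaulay and locally free on the punctured
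spectrum. Completion preserves these properties and the value of $\theta$, so we
may also assume that $R$ is complete. Put $r=\dim R+1$. The maximal ideal of $R$
is generated by $r$ elements, and $R$ has a coefficient field $k$
\cite[28.3]{Matsumura}. Thus $R$ is a quotient of $Q=k[[x_1,\dots,x_r]]$. By the
Auslander--Buchsbaum formula, $R$, $M$ and $N$ have projective dimension one over
$Q$. In particular $R=Q/f$ for some $f\ne0$.

It follows that $M=\coker(A:X_1\to X_0)$, where $X_0$ and $X_1$ are free
$Q$-modules and $AB=f$ and $BA=f$ for some $B:X_0\to X_1$. Modulo $f$, the maps
$A,B,A,\dots$ form a free resolution of $M$ over $R$ \cite[\S5]{Eisenbud}. Let $X$
be the factorization $(A,B)$ of $f$. Similarly $N=\coker(A':Y_1\to Y_0)$, and we
let $Y$ be the factorization $(A',-B')$ of $-f$.

The projection $Y\to N$ induces a surjection of $\Z/2$-graded complexes
$X\otimes Y\to X\otimes N$. Its kernel $X\otimes(Y_1\oplus A'Y_1)$ is contractible,
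because $A':Y_1\to A'Y_1$ is bijective. The even and odd homology modules of
$X\otimes N$ are $\Tor_2^R(M,N)$ and $\Tor_1^R(M,N)$. Hence
$$
\theta^R(M,N)=\chi(X\otimes Y).
$$

It remains to check the hypothesis of Theorem \ref{thm:mf}. Let
$\rho:X_0/fX_0\to M$ be the projection. The module $\Ext^1_R(M,\ker\rho)$ has
finite length, so for $e\gg0$ multiplication by $x_i^e$ on $M$ factors as
$\rho\sigma$ for some $\sigma:M\to X_0/fX_0$. Lift $\sigma$ to $U:X_0\to X_0$. Then
$UA=fG$ and $x_i^e-U=AG'$ for some $G:X_1\to X_0$ and $G':X_0\to X_1$. The first
equation gives $U=GB$, so $x_i^e=GB+AG'$ on $X_0$. Conjugating by $A$ over
$Q[1/f]$ gives $x_i^e=BG+G'A$ on $X_1$. Thus $(G,G')$ is a null-homotopy for
$x_i^e$ on $X$. The same argument applies to $(A',B')$, and negating $G$ then
gives a null-homotopy on $Y$.
\end{proof}

Theorem \ref{thm:intro} follows at once. For $i>\dim R$, the module
$\Tor_i^R(M,N)$ is supported on the non-regular locus $\{\fm_1,\dots,\fm_l\}$, so
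$$
\theta^R(M,N)=\sum_{j=1}^l\theta^{R_{\fm_j}}(M_{\fm_j},N_{\fm_j}).
$$
Each $R_{\fm_j}$ has even dimension and is regular on its punctured spectrum.
So every summand is zero by Theorem \ref{thm:local}.

\begin{rem}
Theorem \ref{thm:local} does not require the singularity to be isolated, but its
hypothesis is needed for both modules. For $R=k[[x,y,z]]/(xy)$, $M=R/(x)$ and
$N=R/(y,z)$, only $N$ satisfies it, and $\theta^R(M,N)=1$.
\end{rem}

\end{document}
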